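\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\wt}{\widetilde}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bi}{\mathbf i}
\newcommand{\bG}{\mathbf G}
\newcommand{\bV}{\mathbf V}
\newcommand{\bX}{\mathbf X}
\newcommand{\bL}{\mathbf L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\pH}{{}^p\mathcal H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Pol}{Pol}
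\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\def\SL{{\rm SL}}
\def\SU{{\rm SU}}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\IC{{\rm IC}}

\begin{document}

\title{Distinction, Ext groups and base change for $\SL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields. For every irreducible representation $\pi$ of $\SL_n(E)$ and every $i\geq0$, we express the dimension of $\Ext^i_{\SL_n(F)}[\pi,\C]$ through the weights in the direct image of the constant sheaf under base change from $\SU(n)$. For $\pi$ generic and $i=0$, this is the multiplicity formula of Anandavardhanan and Prasad.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conjecture of Prasad \cite{pra15} relates the $G(F)$-invariant linear forms on a generic representation of $G(E)$, for $E/F$ a quadratic extension of local fields, to the fibers of a base change map. Anandavardhanan and Prasad \cite{ap18} proved it for $\SL_n$ over $p$-adic fields. An irreducible generic representation $\pi$ of $\SL_n(E)$ is distinguished by $\SL_n(F)$ exactly when its parameter comes from $\SU(n)$ and $\pi$ is generic for a character of $N(E)/N(F)$. The multiplicity is then the number of parameters of $\SU(n)$ above that of $\pi$. The present paper extends their formula to all irreducible representations, and from $\Hom$ to all the groups $\Ext^i$.

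Fix the restriction of the parameter of $\pi$ to the Weil group. The possible monodromy operators form a vector space $\bV$, on which $\pi$ determines a simple equivariant perverse sheaf $\IC_\pi$, as in \cite{vog93}. The parameters of $\SU(n)$ with the given restriction form a smooth variety $\bX$. Base change is a morphism $\beta:\bX\to\bV$, usually not proper. Our main result, Theorem \ref{main}, says that
\[
\dim\Ext^i_{\SL_n(F)}[\pi,\C]=\sum_k\big[\gr^W_{k-i}\pH^k(\beta_!\Q):\IC_\pi\big],
\]
where $W$ is the weight filtration on perverse cohomology. For generic $\pi$ only one fiber of $\beta$ matters, and the formula takes a closed form (Corollary \ref{generic}). In that case the count of \cite{ap18} is the $H^0$ of the fiber, and the rest of its cohomology gives the higher Ext groups. These can be non-zero for every member of an $L$-packet in which just one member is distinguished.

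The closest earlier work beyond the generic case is that of Anandavardhanan and Matringe \cite{am23}. They locate the distinguished members of a distinguished unitary $L$-packet by means of degenerate Whittaker models. For $\GL_n$, unitary representations were treated by Matringe \cite{mat14}, and ladder representations and standard modules by Gurevich \cite{gur15}. The study of Ext groups in branching problems was proposed in \cite{pra18}, and Yang \cite{yan23} developed it for symmetric spaces. That periods should be described by a module built on the dual side is part of the outlook of \cite{bsv}. Shtotland \cite{sht26} has obtained such a description at Iwahori level for $\GL_{2n}/{\rm Sp}_{2n}$.

The proof compares two modules over a Khovanov--Lauda--Rouquier algebra. One consists of $\GL_n(F)$-coinvariants of projective representations, and the other is an equivariant Borel--Moore homology group. We embed both in one explicit module, compatibly with twisting by characters, and show that the images agree. The comparison borrows from the functional equations of intertwining periods \cite{lr03} and from the induction on orbits in \cite{rs90}. To pass from the second module to weights we realize a projective resolution by pure complexes, as Kato does in \cite{kat17}. The Whittaker condition of \cite{ap18} is an input: it fixes the action of the component group.

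For non-generic $\pi$ the answer depends only on Langlands parameters, but it is geometric, and we do not give a combinatorial rule for it. Finite fields and local fields of positive characteristic are not considered.

\section{Preliminaries}

Let $F$ be a finite extension of $\Q_p$, and $E/F$ a quadratic extension with Galois involution $\sigma$. For $n\geq2$ put $\wt G=\GL_n(E)$, $\wt H=\GL_n(F)$, $G=\SL_n(E)$ and $H=\SL_n(F)$. We write $\nu=|\det|_E$, $\tau^*=(\tau^\sigma)^\vee$, and $\times$ for normalized parabolic induction. Cuspidal representations are identified with their parameters. For conjugate orthogonal and conjugate symplectic parameters see \cite{ggp12}.

Let $N$ be the upper triangular unipotent group. Fix a non-degenerate character $\psi$ of $N(E)/N(F)$, and let $V_\psi$ be the $(N(E),\psi)$-coinvariants of $V$. Homology is taken in the category of smooth representations, so $\Ext^i_H[V,\C]$ is dual to $H_i(H,V)$. The $\eta$-eigenspace of an abelian group acting on $U$ is written $U[\eta]$.

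The first of the following facts is due to Flicker \cite{fli91}. The others are in \cite[Theorem 2.3 and \S4]{ap18}, the last relying on \cite{am17}.

\begin{proposition}\label{known}
\begin{enumerate}
\item An irreducible representation of $\wt G$ has at most one $\wt H$-invariant form up to scalars.
\item An irreducible generic representation of $\wt G$ is $\wt H$-distinguished if and only if its parameter is conjugate orthogonal.
\item An irreducible generic $H$-distinguished representation of $G$ is generic for a non-degenerate character of $N(E)/N(F)$.
\end{enumerate}
\end{proposition}

Let $\wt\pi$ be an irreducible representation of $\wt G$, the Langlands quotient of the standard module $\wt I$. Put
\[
A=\{\chi\in\widehat{E^\times}\mid\wt\pi\otimes\chi\cong\wt\pi\},\qquad Y=\{\chi\in A\mid\chi|_{F^\times}=1\}.
\]
By Rodier's theorem $\wt I_\psi$ is a line. For $\chi\in A$ there is therefore a unique operator $T_\chi$ on $\wt I$ which satisfies $gT_\chi=\chi(g)T_\chi g$ and is trivial on $\wt I_\psi$. This defines an action of $A$ on $\wt\pi$. The eigenspaces $\pi_\eta=\wt\pi[\eta]$, $\eta\in\widehat A$, are the members of the $L$-packet $\wt\pi|_G$, and every irreducible representation of $G$ arises in this way.

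We also need the geometric lemma for the Galois pair \cite{lr03,off17}; see \cite[\S2.1]{gur15} for this form of it. Its proof uses Shapiro's lemma and the exactness of Jacquet functors, so it applies in all degrees (cf.\ \cite{yan23}).

\begin{proposition}\label{geom}
Let $Q\subset\wt G$ be the standard parabolic subgroup with blocks $n_1,\dots,n_r$, and $\Sigma$ a smooth representation of its Levi subgroup. The $\wt H$-orbits on $Q\backslash\wt G$ are distinguished from one another by the double coset $Qg\sigma(g)^{-1}Q$. They correspond to the symmetric matrices $(n_{ab})$ of non-negative integers with row sums $n_a$. Put $L=\prod\GL_{n_{ab}}(E)$, in lexicographic order, and $L'=\{(g_{ab})\in L\mid g_{ba}=\sigma(g_{ab})\}$. The subquotient of ${\rm Ind}_Q^{\wt G}\Sigma$ attached to the orbit has $\wt H$-homology $H_*(L',r_L\Sigma)$, naturally in $\Sigma$. Here $r_L$ is the normalized Jacquet functor.
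\end{proposition}

We call this homology the \emph{contribution} of the orbit.

\section{Homology for $(\SL_n(E),\SL_n(F))$}

For each character $\alpha$ of $F^\times$, choose an extension $\wt\alpha$ to $E^\times$. The operators $T_\chi$, $\chi\in Y$, commute with $\wt H$, so $Y$ acts on $\wt H$-homology.

\begin{proposition}\label{reduce}
For $\eta\in\widehat A$,
\[
(1+t)\sum_i\dim H_i(H,\pi_\eta)\,t^i=\frac1{[A:Y]}\sum_{\alpha}\sum_i\dim H_i(\wt H,\wt\pi\otimes\wt\alpha^{-1})[\eta|_Y]\,t^i.
\]
\end{proposition}

\begin{proof}
The group $\wt H/H=F^\times$ acts on $H_i(H,\wt\pi)$, and its subgroup $F^{\times n}$ of finite index acts by scalars. So $H_i(H,\wt\pi)$ is a finite sum of eigenspaces $H_i^\alpha$. The Hochschild--Serre spectral sequence gives $Y$-equivariant exact sequences
\[
0\to H_i^\alpha\to H_i(\wt H,\wt\pi\otimes\wt\alpha^{-1})\to H_{i-1}^\alpha\to0.
\]
The group $A/Y$ permutes the indices $\alpha$ freely. Hence $H_i(H,\pi_\eta)=H_i(H,\wt\pi)[\eta]$ has dimension $[A:Y]^{-1}\sum_\alpha\dim H_i^\alpha[\eta|_Y]$.
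\end{proof}

It remains to find $H_i(\wt H,\wt\pi)$ as a representation of $Y$. Let $\lambda=\sum m_\rho\rho$ be the cuspidal support of $\wt\pi$, and $m=\sum m_\rho$. A \emph{word} is an ordering $\bi=(\rho_1,\dots,\rho_m)$ of $\lambda$, and the $\rho_k$ are its \emph{letters}. Two letters are \emph{linked} if one is the twist of the other by $\nu$. The \emph{exponent} of $\rho$ is the real number $a$ for which $\rho\nu^{-a}$ is unitary. Fix a word $\bi_0$ in which the exponents weakly increase and equal letters are consecutive.

Put $R=\C[[x_1,\dots,x_m]]$, with maximal ideal $\mathfrak m$, and form the smooth $R[\wt G]$-modules
\[
P_\bi=\rho_1\nu^{x_1}\times\dots\times\rho_m\nu^{x_m},\qquad P=\bigoplus_\bi P_\bi.
\]
The completion $S$ of the Bernstein center at $\lambda$ acts on $P_\bi$ through the series invariant under permutations of equal letters. Let $\cA=\End_{S[\wt G]}(P)$. By Bernstein's second adjointness, $P$ is a projective generator of the block completed at $\lambda$. Thus a representation $V$ of finite length with cuspidal support $\lambda$ equals $L(V)\otimes_\cA P$, where $L(V)=\Hom(P,V)$. Moreover, $\dim\Hom(P_\bi,V)$ is the multiplicity of $\rho_1\otimes\dots\otimes\rho_m$ in the Jacquet module of $V$ for the opposite parabolic subgroup.

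Each $(P_\bi)_\psi$ is free of rank one over $R$. Choosing generators, we write $P_\psi=\Pol=\bigoplus_\bi R_\bi$. Let $s_k$ be the transposition $(k,k+1)$. The next lemma is the known description of a block by a Khovanov--Lauda--Rouquier algebra (cf.\ \cite{bk09}), normalized by Whittaker coinvariants.

\begin{lemma}\label{klr}
The algebra $\cA$ acts faithfully on $\Pol$. It is generated by the $R_\bi$ and the operators $\tau_k:R_\bi\to R_{s_k\bi}$ given by
\[
\tau_kf=\begin{cases}(f-s_kf)/(x_k-x_{k+1})&\text{if }\rho_k=\rho_{k+1},\\ s_k\big((x_k-x_{k+1})f\big)&\text{if }\rho_k=\rho_{k+1}\nu,\\ s_kf&\text{otherwise.}\end{cases}
\]
For $\rho_k\neq\rho_{k+1}$, the operator $\tau_k$ is a unit of $R$ times the standard intertwining operator.
\end{lemma}

\begin{proof}
The action is faithful because $P_\bi$ is $R$-torsion-free and is irreducible and generic over the fraction field. By \cite{hei11}, $\cA$ is generated by the $R_\bi$ and by morphisms induced from two adjacent letters. So we may take $m=2$.

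If the letters are equal, the block has one simple object, which is generic. Then $P_\bi$ is the sum of two copies of its projective cover, whose $\psi$-coinvariants are free of rank one over $S$. So $\cA=\End_S(R)$, which is generated by $R$ and $\tau_1$.

If the letters differ, Frobenius reciprocity shows that $\End(P_\bi)=R$ and that the standard intertwining operator generates $\Hom(P_\bi,P_{s_1\bi})$. This operator acts on $\Pol$ through the inverse of the local coefficient. By \cite{sha84}, that inverse is a unit times $L(z,\rho_1\times\rho_2^\vee)/L(1-z,\rho_1^\vee\times\rho_2)$, with $z=x_1-x_2$. This quotient has a simple zero at $z=0$ if $\rho_1=\rho_2\nu$, and is a unit otherwise.
\end{proof}

For $\chi\in A$, let $T_\chi:P_\bi\to P_{\chi\bi}$ be the $R$-linear twisting isomorphism that matches the chosen generators of $R_\bi$ and $R_{\chi\bi}$. By Lemma \ref{klr} these maps define an action of $A$ on $P$. The induced actions on $\Pol$ and $\cA$ just relabel the words.

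Let $\Inv(\bi)$ be the set of involutions $w\in S_m$ such that $\rho_{w(k)}=\rho_k^*$ for all $k$, and $\rho_k$ is conjugate orthogonal whenever $w(k)=k$. It is non-empty exactly when $\lambda$ is conjugate orthogonal. For $w\in\Inv(\bi)$, let $I_w\subset R$ be the prime ideal generated by the $x_k+x_{w(k)}$.

Number the occurrences of each letter from left to right. Then $w$ gives a permutation $w_\rho\in S_{m_\rho}$ for each $\rho$. Write $v\leq w$ if $v_\rho\leq w_\rho$ in the Bruhat order for all $\rho$. The largest element of $\Inv(\bi)$ is the one for which every $w_\rho$ reverses the order.

Also fix a total order $\prec$ on $\Inv(\bi)$ refining the length of $w$ as a permutation of blocks in $S_n$. Then $v<w$ implies $v\prec w$. If $I_v\subsetneq I_w$, then $v$ is obtained from $w$ by pairing off fixed points with equal letters. Hence
\begin{equation}\label{primes}
I_v\subsetneq I_w\ \Longrightarrow\ v\succ w.
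\end{equation}
An \emph{orbit filtration} of an $R$-module $L$ is an exhaustive decreasing filtration $L^{\succeq w}$, $w\in\Inv(\bi)$, with $L^{\succeq w}/L^{\succ w}\cong R/I_w$.

Put $\cM=\bigoplus\cM_\bi$, where $\cM_\bi=H_0(\wt H,P_\bi)$. This is an $\cA$-module with a compatible action of $Y$.

\begin{lemma}\label{orbits}
For $w\in\Inv(\bi)$, the orbit $\Omega_w$ given by the block permutation $w$ contributes $R/I_w$ to the homology of $P_\bi$, in degree $0$. No other orbit contributes. Consequently $\cM_\bi$ has an orbit filtration, and there are $Y$-equivariant isomorphisms
\begin{equation}\label{tor}
H_i(\wt H,\wt\pi)\cong\Tor_i^\cA(L(\wt\pi),\cM).
\end{equation}
\end{lemma}

\begin{proof}
By cuspidality, only orbits given by an involution $w$ of the blocks can contribute. For these, $L'$ is a product of general linear groups. The inducing representation is projective for the subgroup of $L'$ on which all determinants are units. The coinvariants of $\bigotimes\rho_k$ under this subgroup form a sum of characters of the quotient lattice. By Schur's lemma and Proposition \ref{known}, the trivial character occurs once if $w\in\Inv(\bi)$, and otherwise not at all. A Koszul complex computes the homology of the lattice. It is exact for a non-trivial character, and it resolves $R/I_w$ for the trivial one.

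The union of the Bruhat cells of length at least $d$ is open, so the orbits can be taken in the order $\prec$. This gives the filtration and shows that $P$ has no higher homology. For \eqref{tor}, resolve $L(\wt\pi)$ by free $\cA\rtimes Y$-modules and apply $\otimes_\cA P$.
\end{proof}

\section{Invariant forms and Whittaker coinvariants}

In this section $\lambda$ is conjugate orthogonal. We embed $\cM$ in an explicit module, keeping track of $Y$.

Let $\chi\in Y$. It has finite order, so it preserves exponents. Hence $\chi\bi_0$ can be brought back to $\bi_0$ by operators $\tau_k$ that exchange distinct letters of equal exponent. Let $T'_\chi$ be the composite of $T_\chi$ with these operators. It acts on $\bar P=P_{\bi_0}/\mathfrak mP_{\bi_0}$, and acts trivially on the line $\bar P_\psi$.

\begin{lemma}\label{sign}
The space $H_0(\wt H,\bar P)$ has dimension at most one, and $T'_\chi$ acts trivially on it.
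\end{lemma}

\begin{proof}
Group the letters by exponent, so that $\bar P=\xi_1\nu^{a_1}\times\dots\times\xi_r\nu^{a_r}$ with $a_1<\dots<a_r$ and each $\xi_j$ irreducible and unitary. For $0<t\leq1$, let $\bar P_t$ be obtained by replacing $a_j$ with $ta_j$, and apply Proposition \ref{geom} to these $r$ blocks. An orbit can contribute only if it pairs letters of opposite exponents, so only the open orbit does. Its contribution in degree $0$ does not depend on $t$. It has dimension at most one, by Schur's lemma and Proposition \ref{known}(1).

On $\bar P$, the operator $T'_\chi$ has the form $(T'_\chi f)(g)=\chi(g)T_0f(g)$, where $T_0$ is an operator on $\bigotimes\xi_j$. The same formula defines it on each $\bar P_t$. Its action on the contribution of the open orbit is independent of $t$. So is its action on $(\bar P_t)_\psi$, which is computed on the open Bruhat cell. We may therefore take $t$ so small that $\bar P_t$ is irreducible and generic.

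Now $T'_\chi$ is trivial on the $\psi$-generic constituent of $\bar P_t|_G$. As it commutes with $\wt H$, it is trivial on all $\wt H$-translates of that constituent. The non-degenerate characters of $N(E)/N(F)$ are conjugate under the diagonal torus of $\wt H$. So, by Proposition \ref{known}(3), an invariant form vanishes on all the other constituents.
\end{proof}

Let $J\subset S$ be generated by the coefficients of the polynomials
\[
\prod_{\rho_k=\rho}(Z-x_k)-\prod_{\rho_k=\rho^*}(Z+x_k),
\]
as $\rho$ varies. Put $\bar S=S/J$, which is a power series ring, and $\bar R_\bi=R_\bi/JR_\bi$.

\begin{lemma}\label{cyclic}
We have $JR_\bi=\bigcap_wI_w$, and $\cM_{\bi_0}\cong\bar R_{\bi_0}$.
\end{lemma}

\begin{proof}
The ring $\bar R_\bi$ is free over $\bar S$, hence Cohen--Macaulay. Its support is the union of the zero sets of the $I_w$. At a generic point of this union, the coordinates attached to any one letter are distinct, so $R$ is \'etale over $S$ there. Thus $\bar R_\bi$ is reduced.

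By Lemma \ref{sign} and Nakayama's lemma, $\cM_{\bi_0}$ is cyclic. By the orbit filtration, its associated primes are among the $I_w$, and it has length one at the minimal ones. It remains to exclude embedded primes. Localize at a non-minimal $I_w$, with residue field $\kappa$. By \eqref{primes} we obtain an exact sequence
\[
0\to L\to(\cM_{\bi_0})_{I_w}\to\kappa\to0,
\]
where $L$ is non-zero and contains no copy of $\kappa$. A copy of $\kappa$ in the middle term would split this sequence. That is impossible for a cyclic module over a local ring.
\end{proof}

Let $D\in S$ be the product of the $x_l-x_k$ over the pairs with $\rho_l=\rho_k\nu$. It lies in no $I_w$, because two linked letters cannot both have exponent $0$. Put
\[
\cP=\Pol\otimes_S\bar S[1/D]=\bigoplus_\bi\bar R_\bi[1/D],
\]
with $Y$ acting by relabeling. Let $\res_w:\cP_\bi\to(R/I_w)[1/D]$ be the reduction map. By Lemma \ref{cyclic}, an element of $\cP_\bi$ is determined by its images under all the $\res_w$.

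Call an $\cA$-submodule $L\subset\cP$ a \emph{lattice} if $L_{\bi_0}=\bar R_{\bi_0}$ and every $L_\bi$ has an orbit filtration. After $D$ is inverted, the $\tau_k$ for distinct letters become invertible. So a lattice satisfies $L[1/D]=\cP$.

\begin{proposition}\label{embed}
The $\cA$-module $\cM$ is $Y$-equivariantly isomorphic to a lattice.
\end{proposition}

\begin{proof}
The divided differences and $R$ generate $\End_S(R_{\bi_0})$. Hence $\cM_{\bi_0}=R_{\bi_0}\otimes_SM$ for an $S$-module $M$, and $M\cong\bar S$ by Lemma \ref{cyclic}. Also $\cA[1/D]=\End_S(\Pol)[1/D]$, so
\[
\cM[1/D]=\Pol\otimes_SM[1/D].
\]
The orbit filtration shows that $\cM$ has no $D$-torsion, so $\cM$ embeds in this module.

On it, $T_\chi$ acts as $\chi\otimes t_\chi$, for a semilinear action $t_\chi$ of $Y$ on $M[1/D]$. For $u\in M$ we have $T'_\chi(1\otimes u)=1\otimes t_\chi u$. So $t_\chi$ preserves $M$, and by Lemma \ref{sign} it acts trivially on the residue line of $M$. Averaging a generator over $Y$ gives an invariant generator, and hence an equivariant isomorphism $M\cong\bar S$.
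\end{proof}

\begin{lemma}\label{leading}
Let $L$ be a lattice and $w\in\Inv(\bi)$.
\begin{enumerate}
\item If $L'\subset L_\bi$ is an $R$-submodule and $I_w$ is in the support of $L_\bi/L'$, then $\res_wL'=0$.
\item The map $\res_w$ identifies $L_\bi^{\succeq w}/L_\bi^{\succ w}$ with a non-zero principal fractional ideal $\fg_L(\bi,w)$ of $R/I_w$.
\item $L_\bi^{\succeq w}=\{f\in L_\bi\mid\res_vf=0\text{ for all }v\prec w\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The localization of $L_\bi$ at $I_w$ is the local ring $(\bar R_\bi)_{I_w}$. In (1), $L'$ localizes to a proper ideal, which proves the claim. In particular $\res_w$ kills $L_\bi^{\succ w}$. By \eqref{primes}, $L_\bi^{\succeq w}$ localizes to the whole ring. So $\res_w$ is non-zero on the graded piece $R/I_w$, and hence injective on it. This proves (2), and (3) follows.
\end{proof}

\section{Base change from $\SU(n)$ on varieties of parameters}

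Regard $\lambda$, for the moment arbitrary, as a representation of $W_E$ on $\C^n$. Its centralizer is $\bG=\prod\GL_{m_\rho}(\C)$. Put
\[
\bV=\{y\in M_n(\C)\mid\lambda(\gamma)y\lambda(\gamma)^{-1}=|\gamma|y\text{ for all }\gamma\in W_E\}.
\]
Let $\bG^+$ be the group of $h\in\GL_n(\C)$ with $\lambda(\gamma)h=\chi_h(\gamma)h\lambda(\gamma)$ for some character $\chi_h$.

The group $\bG$ has finitely many orbits on $\bV$, and its stabilizers are connected. Let $(\lambda,y)$ be the Weil--Deligne parameter of $\wt\pi$, and $O=\bG y$. The map $h\mapsto\chi_h$ identifies the component group of the stabilizer of $y$ in $\bG^+$ with $A$. For $\pi=\pi_\eta$, let $\IC_\pi$ be the simple $\bG^+$-equivariant perverse sheaf attached to $\bG^+y$ and $\eta$. Its multiplicity in a semisimple equivariant perverse sheaf $\mathcal K$ is $\dim\Hom(\IC(O),\mathcal K)[\eta]$. Our sheaves $\mathcal K$ are defined over $\Q$, so replacing $\eta$ by $\eta^{-1}$ makes no difference.

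Let $\bX$ be the variety of Weil--Deligne parameters of $\SU(n)$ whose restriction to $W_E$ equals the projectivization of $\lambda$. Let $\beta:\bX\to\bV$ be the map that records the monodromy operator. We make these explicit.

Fix $c\in W_F\setminus W_E$. An extension of the projectivization of $\lambda$ to $W_F$ is determined by the image of $c$, which acts on $\PGL_n(\C)$ by $h\mapsto C\,{}^th^{-1}C^{-1}$. The condition on the invertible matrix $C$, taken up to scalars, is that it be an eigenvector for the Asai representation
\[
\gamma\cdot C=\lambda(c\gamma c^{-1})\,C\,{}^t\lambda(\gamma)\quad(\gamma\in W_E),\qquad c\cdot C=\lambda(c^2)\,{}^tC.
\]
The monodromy operator must be fixed by the involution $\theta(y)=-|c|^{-1}C\,{}^ty\,C^{-1}$ of $\bV$.

Let $\wt\bX$ be the variety of such pairs $(C,y)$, so that $\bX=\wt\bX/\C^\times$. It is the disjoint union of the parts $\wt\bX^\alpha$ on which the eigencharacter is $\alpha\in\widehat{F^\times}$. An element $h\in\bG^+$ acts by $(C,y)\mapsto(hC\,{}^th,hyh^{-1})$ and multiplies $\alpha$ by $\chi_h|_{F^\times}$. The variety $\wt\bX^\alpha$ for $\lambda$ is the variety $\wt\bX^1$ for $\lambda\otimes\wt\alpha^{-1}$. Finally, $\wt\bX^1$ is non-empty exactly when $\lambda$ is conjugate orthogonal. In that case $\wt\bX^1=\bG\times^K\bV^\theta$, where $K=\bG^\theta$ has a factor ${\rm O}_{m_\rho}$ or ${\rm Sp}_{m_\rho}$ for each conjugate orthogonal or conjugate symplectic $\rho$, and a factor $\GL_{m_\rho}$ for each pair $\rho\neq\rho^*$.

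We use equivariant mixed Hodge modules \cite{sai90,tub24}. Recall that a complex is pure of weight $0$ if each $\pH^k$ is pure of weight $k$. Graded modules over $\Q$ will not be distinguished from their complexified completions. This does not affect $\Tor$ against finite-dimensional graded modules.

For a word $\bi$, let $\mathcal B_\bi$ be the variety of $W_E$-stable flags $\C^n=\mathcal E^1\supset\dots\supset\mathcal E^{m+1}=0$ with $\mathcal E^k/\mathcal E^{k+1}\cong\rho_k$. Let $\wt{\mathcal B}_\bi$ be the vector bundle over it of the $y\in\bV$ with $y\mathcal E^k\subset\mathcal E^{k+1}$ for all $k$. Let $p:\bigsqcup\wt{\mathcal B}_\bi\to\bV$ be the projection, and $\bL=p_*\Q$.

By Varagnolo and Vasserot \cite{vv11}, $\Ext^*_\bG(\bL,\bL)$ acts faithfully on $H^*_\bG(\bL)=\Pol$, and it is generated by the operators in Lemma \ref{klr}. So it is identified with $\cA$. The identification respects $A$, which acts on both copies of $\Pol$ by relabeling.

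The fibers of $p$ have affine pavings, and $\bL=\bigoplus_{O'}\IC(O')\otimes W_{O'}$, summed over all $\bG$-orbits. The multiplicity spaces $W_{O'}$ are the simple $\cA$-modules, and $\cA$ has finite global dimension \cite[\S\S1--2]{kat14}. The following lemma is the usual geometric parametrization \cite{zel81}, with the action of $A$ included.

\begin{lemma}\label{simple}
There is an $A$-equivariant isomorphism $L(\wt\pi)\cong W_O^*$.
\end{lemma}

\begin{proof}
Let $K_y=H_*(p^{-1}(y))$, a right $\cA$-module. By \cite[Theorem 1.3]{kat14} and \cite{kat17}, it is the largest module with head $W_O^*$ whose other constituents belong to orbits containing $O$ in their boundary.

The $\bi$-components of $K_y$ and of $L(\wt I)$ have the same dimension. Indeed, both dimensions count the ways to obtain $\bi$ by shuffling the segments of $(\lambda,y)$, each read in increasing order. For $K_y$ this follows by counting the flags fixed by the torus that scales the segments, and for $L(\wt I)$ by computing Jacquet modules. Hence the two modules have the same constituents. As $O$ varies, both families have unitriangular decomposition matrices, with the heads on the diagonal. So their heads agree. Thus $K_y$ surjects onto $L(\wt I)$, and the surjection is an isomorphism.

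The endomorphisms of this module are scalars, so the two actions of $A$ on it differ by a character. Consider the line $L(\wt I)\otimes_\cA\Pol=\wt I_\psi$. The first action is trivial on it by definition. So is the second, because restriction to $p^{-1}(y)$ gives a non-zero invariant pairing $K_y\otimes_\cA\Pol\to\C$. The actions therefore agree, and we pass to the heads.
\end{proof}

For the rest of this section $\lambda$ is conjugate orthogonal. Let $\cF$ be the direct image with compact supports of $\Q$ under $\wt\bX^1\to\bV$, and put
\[
\cM'=\Ext^*_\bG(\cF,\bL).
\]
This is an $\cA$-module with an action of $Y$. Up to a shift and a Tate twist, $\cM'_\bi$ is the $K$-equivariant Borel--Moore homology of $Z_\bi=\wt{\mathcal B}_\bi\cap p^{-1}(\bV^\theta)$.

For $w\in\Inv(\bi)$, consider its inversions, the pairs $k<l$ with $w(k)>w(l)$. Put $\epsilon(k,l)=1$ if $\rho_k=\rho_l$, put $\epsilon(k,l)=-1$ if $\rho_k=\rho_l\nu$, and put $\epsilon(k,l)=0$ otherwise. There are two exceptions, both with $l=w(k)$, in which we set $\epsilon(k,l)=0$:
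\begin{itemize}
\item $\rho_k=\rho_l$ is conjugate symplectic;
\item $\rho_k=\rho_l\nu$, and the discrete series quotient of $\rho_l\times\rho_k$ has a conjugate orthogonal parameter.
\end{itemize}
Define
\[
g(\bi,w)=\prod(x_k-x_l)^{\epsilon(k,l)}\in(R/I_w)[1/D],
\]
the product being over the inversions modulo $(k,l)\sim(w(l),w(k))$. Suppose that $(k,k+1)$ is an inversion and $w(k)\neq k+1$, and put $s=s_k$. Conjugation by $s$ removes exactly the class of this inversion, so
\begin{equation}\label{recursion}
g(s\bi,sws)=\pm s\big((x_k-x_{k+1})^{-\epsilon(k,k+1)}g(\bi,w)\big).
\end{equation}

\begin{proposition}\label{geomlattice}
The module $\cM'$ vanishes in odd degrees and has Hodge type $(j,j)$ in degree $2j$. It is $Y$-equivariantly isomorphic to a lattice, and $\fg_{\cM'}(\bi,w)$ is generated by $g(\bi,w)$.
\end{proposition}

\begin{proof}
The $K$-orbits on $\mathcal B_\bi$ are indexed by $\Inv(\bi)$, and the closure of the orbit of $w$ contains only orbits with $v\geq w$ \cite{rs90}. The orbit of $w$ contains a flag split by a decomposition $\C^n=\bigoplus E_k$ with $C\in\bigoplus E_k\otimes E_{w(k)}$. The reductive part of its stabilizer is a product of copies of $\C^\times$ and $\{\pm1\}$, with equivariant cohomology $R/I_w$. Over this orbit $Z_\bi$ is a vector bundle $Z_w$, whose homology is generated freely over $R/I_w$ by its fundamental class. All these groups lie in even degrees. This gives the Hodge types and an orbit filtration.

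We have $H^*_K({\rm pt})=\bar S$, and hence $\bigoplus H^*_K(\wt{\mathcal B}_\bi)=\Pol\otimes_S\bar S$. Push forward along $Z_\bi\subset\wt{\mathcal B}_\bi$ and divide by the Euler class of $\bV/\bV^\theta$, which divides $D$. This defines a map $\cM'\to\cP$. It is $\cA$-linear and $Y$-equivariant, since the pushforward is induced by the inclusion $\wt\bX^1\subset(\bG/K)\times\bV$. We have $\wt{\mathcal B}_{\bi_0}=\mathcal B_{\bi_0}\times\bV$, so the map takes $\cM'_{\bi_0}$ isomorphically onto $\bar R_{\bi_0}$. It is therefore an isomorphism after inverting $D$. As $\cM'$ has no $D$-torsion, the map is injective.

The map $\res_w$ is restriction to the point given by the split flag and $y=0$. Let $\mathfrak b\subset{\rm Lie}\,\bG$ be the stabilizer of this flag, and $\mathfrak n\subset\bV$ the fiber of $\wt{\mathcal B}_\bi$ over it. The normal space to $Z_w$ is the sum of ${\rm Lie}\,\bG/(\mathfrak b+{\rm Lie}\,K)$ and $(\mathfrak n+\bV^\theta)/\bV^\theta$. So $\fg_{\cM'}(\bi,w)$ is generated by the quotient of Euler classes
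\[
e\big({\rm Lie}\,\bG/(\mathfrak b+{\rm Lie}\,K)\big)\big/e\big(\bV/(\mathfrak n+\bV^\theta)\big).
\]
The two spaces here are the $(-1)$-eigenspaces of $\theta$ on ${\rm Lie}\,\bG/(\mathfrak b+\theta\mathfrak b)$ and $\bV/(\mathfrak n+\theta\mathfrak n)$. These quotients are sums of lines of maps $E_l\to E_k$, of weight $x_k-x_l$. The lines are indexed by the inversions with $\rho_k=\rho_l$ and with $\rho_k=\rho_l\nu$ respectively. The involution $\theta$ exchanges the lines of $(k,l)$ and $(w(l),w(k))$. If $l=w(k)$, it acts on the line by $+1$ precisely in the two exceptional cases above. The quotient of Euler classes is therefore $\pm g(\bi,w)$.
\end{proof}

\begin{proposition}\label{weights}
As a representation of $Y$, the dual of $\Tor_i^\cA(W_O^*,\cM')$ is
\[
\bigoplus_k\Hom\big(\IC(O),\gr^W_{k-i}\pH^k\cF\big),
\]
where $\Hom$ is taken between the underlying perverse sheaves.
\end{proposition}

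\begin{proof}
We work equivariantly for the preimage of $Y$ in $\bG^+$. Write $\mathsf E=\Ext^*_\bG(-,\bL)$. Call a complex \emph{special} if it is a finite sum of objects $\IC(O')[2j-\dim O'](j)$, normalized to be pure of weight $0$. The complex $\bL$ is special. The functor $\mathsf E$ takes special complexes to projective modules, and $\mathsf E(\IC(O'))$ has head $W_{O'}$.

Put $\cF_0=\cF$. Suppose that $\mathsf E(\cF_i)$ is finitely generated, vanishes in odd degrees, and has type $(j,j)$ in degree $2j$. Choose a $Y$-equivariant graded projective cover $\mathsf E(\cQ_i)\to\mathsf E(\cF_i)$ with $\cQ_i$ special. By Yoneda's lemma it is given by a morphism $\cF_i\to\cQ_i$. This morphism is a Hodge class, so it lifts to mixed Hodge modules, because $\Ext^2$ vanishes for mixed Hodge structures. Let $\cF_{i+1}$ be its cone. Then
\[
0\to\mathsf E(\cF_{i+1})\to\mathsf E(\cQ_i)\to\mathsf E(\cF_i)\to0
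\]
is exact, and the construction can be repeated.

The $\mathsf E(\cQ_i)$ form a minimal projective resolution of $\cM'$. Therefore the dual of $\Tor_i^\cA(W_O^*,\cM')$ is $\bigoplus_j\Hom(\IC(O),\pH^j\cQ_i)$. Since the global dimension is finite, $\mathsf E(\cF_i)=0$ for large $i$. The summands of $\bL$ generate the equivariant derived category, so $\cF_i=0$ for such $i$. We obtain a spectral sequence of mixed Hodge modules
\[
E_1^{i,j}=\pH^j\cQ_i\ \Longrightarrow\ \pH^{i+j}\cF.
\]
By minimality, no component of $\cQ_i\to\cQ_{i+1}$ is an isomorphism between simple summands, so $d_1=0$. The later differentials vanish because $E_1^{i,j}$ is pure of weight $j$. Thus $\gr^W_{k-i}\pH^k\cF=\pH^{k-i}\cQ_i$.
\end{proof}

\section{Ext groups and the base change map}

We first compare the two lattices, still assuming that $\lambda$ is conjugate orthogonal.

\begin{lemma}\label{sameleading}
For all $\bi$ and $w$, the ideal $\fg_\cM(\bi,w)$ is generated by $g(\bi,w)$.
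\end{lemma}

\begin{proof}
Since $\cM_{\bi_0}=\cM'_{\bi_0}$, the assertion holds for $\bi_0$, by Lemma \ref{leading}(3) and Proposition \ref{geomlattice}. Every word is reached from $\bi_0$ by exchanging distinct adjacent letters. So it suffices to show that, for $\rho_k\neq\rho_{k+1}$ and $s=s_k$, the assertions for $(\bi,w)$ and $(s\bi,sws)$ are equivalent.

For an open $\wt H$-stable subset $\Omega$ of the flag variety, let $\cM(\Omega)$ be the coinvariants of the functions in $P_\bi$ supported in $\Omega$. By Lemma \ref{orbits} it is a submodule of $\cM_\bi$. By Lemma \ref{leading}(1), $\res_w$ kills it if $\Omega$ does not contain $\Omega_w$. It follows that $\res_w\cM(\Omega)=\fg_\cM(\bi,w)$ whenever $\Omega_w$ is a closed subset of $\Omega$.

Now merge the blocks $k$ and $k+1$. Both $P_\bi$ and $P_{s\bi}$ are induced from the resulting parabolic subgroup $Q$. Up to a unit, $\tau_k$ is induced by the standard intertwining operator on $\Sigma=\rho_k\nu^{x_k}\times\rho_{k+1}\nu^{x_{k+1}}$, so it respects supports in $Q\backslash\wt G$. The orbits $\Omega_w$ and $\Omega_{sws}$ lie over one orbit in $Q\backslash\wt G$. Since $\rho_k\neq\rho_{k+1}$, they are the only contributing orbits over it for their respective words. Hence, if $\tau_k$ is bijective on the contribution of this orbit, then
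\begin{equation}\label{transport}
\fg_\cM(s\bi,sws)=\tau_k\,\fg_\cM(\bi,w).
\end{equation}
There are three cases.

If the letters are not linked, $\tau_k=s$ is invertible. Then \eqref{transport} holds, and $g(s\bi,sws)=\pm s\,g(\bi,w)$.

Suppose that they are linked and $w(k)\neq k+1$. They are not both fixed by $w$. Interchanging $(\bi,w)$ and $(s\bi,sws)$ if necessary, we may assume $w(k)>w(k+1)$. In Proposition \ref{geom}, the pieces of a block are ordered according to the blocks with which they are paired. So the contribution is a functor of the $\rho_{k+1}\otimes\rho_k$-component of the Jacquet module of $\Sigma$. The standard intertwining operator is an isomorphism on this component, since under Frobenius reciprocity it corresponds to the projection onto it. Thus \eqref{transport} holds, and it agrees with \eqref{recursion}.

Suppose finally that they are linked and $w(k)=k+1$. The contribution is then a functor of the Galois coinvariants of $\Sigma$, so we may take $m=2$. Let $P_+$ and $P_-$ belong to the increasing and the decreasing word, and let $\tau_\pm:P_\pm\to P_\mp$ be the two operators. Both modules of coinvariants are free of rank one over $\C[[x_1]]$, and $\tau_-\tau_+=\pm2x_1$ on them. So exactly one of $\tau_\pm$ is bijective on coinvariants.

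Modulo $\mathfrak m$, the image of $\tau_+$ is the discrete series quotient $\delta$ of $P_+/\mathfrak mP_+$, and the image of $\tau_-$ is the kernel of the map onto $\delta$. If $\tau_+$ is bijective on coinvariants, then $\delta$ is distinguished. Conversely, if $\delta$ is distinguished, the unique invariant form on $P_+/\mathfrak mP_+$ kills the image of $\tau_-$, so $\tau_-$ is not bijective. By Proposition \ref{known}(2), the bijective operator is therefore $\tau_+$ if the parameter of $\delta$ is conjugate orthogonal, and $\tau_-$ otherwise. For the decreasing word, $\epsilon(k,k+1)$ is respectively $0$ and $-1$. In both cases \eqref{transport} agrees with the definition of $g$.
\end{proof}

\begin{proposition}\label{equal}
The lattices $\cM$ and $\cM'$ are equal.
\end{proposition}

\begin{proof}
For each $\bi$ and $w$ we construct $b\in\cM_\bi\cap\cM'_\bi$ such that
\begin{equation}\label{triangular}
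\res_wb=g(\bi,w),\qquad\res_vb=0\ \text{ unless }v\geq w.
\end{equation}
By Lemmas \ref{leading} and \ref{sameleading} and Proposition \ref{geomlattice}, these elements generate both lattices over $R$.

If $w$ is the largest element of $\Inv(\bi)$, then \eqref{triangular} determines $b\in\cP_\bi$. This element lies in the smallest step of both orbit filtrations. In general we use descending induction on the length of $w$ in $S_m$, for all words at once.

We need one observation. Suppose that $w(k)<w(k+1)$, put $s=s_k$, and let $w'\in\langle s\rangle w\langle s\rangle$. Suppose that $b'\in\cP_{s\bi}$ satisfies \eqref{triangular} for $w'$. Then $\res_v(\tau_kb')=0$ unless $v\geq w$.

For distinct letters this holds because $w'=sws$ and $v\mapsto svs$ preserves the order. For equal letters, $\res_v(\tau_kb')$ is determined by the $\res_{v'}b'$ with $v'\in\langle s\rangle v\langle s\rangle$. Indeed, if $v$ does not fix both $k$ and $k+1$, then $x_k-x_{k+1}\notin I_v$ and the formula for $\tau_k$ can be reduced modulo $I_v$. If $v$ fixes both, then $\res_v$ factors through $\res_{vs}$, which commutes with $\tau_k$. So $\res_v(\tau_kb')\neq0$ implies $v'\geq w'$ for some such $v'$. Passage to the minimal element of a double coset preserves the Bruhat order, and $w$ is minimal in its double coset. Hence $v\geq w$.

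Suppose first that $w(k)<w(k+1)$ for some $k$ such that $k$ and $k+1$ are not both fixed. Then $w'=sws$ is longer than $w$. Take $b'$ for $(s\bi,w')$ and put $b=\tau_kb'$. If the letters are equal, then $w<w'$, so $\res_wb'=0$. In all cases \eqref{recursion} gives $\res_wb=\pm g(\bi,w)$.

If there is no such $k$, the fixed points of $w$ form an interval. Moreover, every pair $k<l$ that does not consist of two fixed points is an inversion. If the letters at the fixed points are distinct, then $w$ is the largest element, which has been dealt with.

Otherwise two of these letters are equal. Distinct letters at fixed points are not linked, so exchanging them is invertible and preserves the problem. We may thus assume that $k$ and $k+1$ are fixed and $\rho_k=\rho_{k+1}$. Take $b'$ for $(\bi,ws)$. The inversions of $ws$ are those of $w$ together with $(k,k+1)$. So $g(\bi,ws)=(x_k-x_{k+1})h$, where $h$ reduces to $\pm g(\bi,w)$ modulo $I_w$. Then $\res_{ws}(\tau_kb')=h+sh$, and $b=\pm\frac12\tau_kb'$ satisfies \eqref{triangular}.
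\end{proof}

We can now prove the main theorem, in which there is no hypothesis on $\lambda$.

\begin{theorem}\label{main}
Let $E/F$ be a quadratic extension of $p$-adic fields, and $\pi$ any irreducible smooth representation of $\SL_n(E)$. Let $\beta:\bX\to\bV$ be the base change map from $\SU(n)$ and $\IC_\pi$ the perverse sheaf attached to $\pi$, as in \S5. Then for every $i\geq0$,
\[
\dim\Ext^i_{\SL_n(F)}[\pi,\C]=\sum_k\big[\gr^W_{k-i}\pH^k(\beta_!\Q):\IC_\pi\big].
\]
In particular, $\pi$ is distinguished by $\SL_n(F)$ if and only if $\IC_\pi$ occurs in $\gr^W_k\pH^k(\beta_!\Q)$ for some $k$.
\end{theorem}

\begin{proof}
Write $\pi=\pi_\eta$. Let $\wt\beta:\wt\bX\to\bV$ be the projection and $\wt\beta^\alpha$ its restriction to $\wt\bX^\alpha$. Apply \eqref{tor}, Lemma \ref{simple} and Propositions \ref{equal} and \ref{weights} to $\wt\pi\otimes\wt\alpha^{-1}$. They give $Y$-equivariant isomorphisms
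\[
H_i(\wt H,\wt\pi\otimes\wt\alpha^{-1})^*\cong\bigoplus_k\Hom\big(\IC(O),\gr^W_{k-i}\pH^k(\wt\beta^\alpha_!\Q)\big).
\]
If $\lambda\otimes\wt\alpha^{-1}$ is not conjugate orthogonal, both sides are zero. The group $A/Y$ permutes the $\wt\bX^\alpha$ freely. Hence Proposition \ref{reduce} becomes
\begin{equation}\label{almost}
(1+t)\sum_i\dim\Ext^i_H[\pi,\C]\,t^i=\sum_{i,k}\big[\gr^W_{k-i}\pH^k(\wt\beta_!\Q):\IC_\pi\big]t^i.
\end{equation}

The $\C^\times$-bundle $\wt\bX\to\bX$ has zero rational Chern class, because $\det C$ trivializes its $n$-th power. So there are equivariant exact sequences
\[
0\to\pH^{k-1}(\beta_!\Q)\to\pH^k(\wt\beta_!\Q)\to\pH^{k-2}(\beta_!\Q)(-1)\to0.
\]
They show that the right side of \eqref{almost} is $(1+t)$ times the same expression for $\beta$. Cancelling $1+t$ proves the theorem.
\end{proof}

For generic representations the formula can be evaluated. Let $\mu$ be a parameter of $\SU(n)$ whose base change is the parameter of $\pi$, represented by a point of $\beta^{-1}(y)$ with eigencharacter $\alpha$. Write the conjugate orthogonal parameter of $\wt\pi\otimes\wt\alpha^{-1}$ as $\bigoplus\delta^{\oplus m_\delta}$, with the $\delta$ irreducible and distinct. In the vector space with basis $u_{\delta,j}$, $1\leq j\leq m_\delta$, consider the span of the vectors
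\[
u_{\delta,j}-(-1)^ju_{\delta^*,j}.
\]
Let $U_\mu$ be the quotient of this span by the line through $\sum_\delta(\dim\delta)u_{\delta,1}$. The group $Y$ acts on $U_\mu$ by twisting the $\delta$.

\begin{corollary}\label{generic}
If $\pi=\pi_\eta$ is generic, then
\[
\dim\Ext^i_{\SL_n(F)}[\pi,\C]=\sum_k\dim\gr^W_{k+i}H^k(\beta^{-1}(y),\C)[\eta]=\sum_\mu\dim\big({\textstyle\bigwedge^i}U_\mu\big)[\eta|_Y],
\]
where $\mu$ runs over the equivalence classes of parameters of $\SU(n)$ whose base change is the parameter of $\pi$.
\end{corollary}

\begin{proof}
The orbit $O$ is open, so the multiplicity of $\IC_\pi$ is read from the stalk $H^*_c(\beta^{-1}(y))$. The fiber is smooth, and Poincar\'e duality gives the first equality.

The fiber of $\wt\bX^\alpha$ over $y$, when non-empty, is a single orbit $Z/Z^\theta$ of the connected stabilizer $Z$ of $y$ in $\bG$ \cite[Theorem 8.1]{ggp12}. So the classes $\mu$ correspond to the $A$-orbits on the components of $\beta^{-1}(y)$, and each component has stabilizer $Y$.

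Up to homotopy, $Z$ is $\prod\GL_{m_\delta}(\C)$, and $Z/Z^\theta$ is a product of spaces $\GL_a/{\rm O}_a$, $\GL_a/{\rm Sp}_a$ and $(\GL_a\times\GL_a)/\GL_a$. The ring $H^*(Z)$ is an exterior algebra on classes $u_{\delta,j}$ of degree $2j-1$ and weight $2j$, and $\theta u_{\delta,j}=(-1)^ju_{\delta^*,j}$. By the classical calculation for these spaces \cite{bor53}, the orbit map identifies $H^*(Z/Z^\theta)$ with the subalgebra generated by the anti-invariant primitive classes. This identification does not depend on the base point, so it is $Y$-equivariant.

Dividing by $\C^\times$ removes the class of the determinant, which is $Y$-invariant. So the component has cohomology $\bigwedge^*U_\mu$ as a representation of $Y$. On $\bigwedge^iU_\mu$ the weight exceeds the degree by $i$, which gives the second equality.
\end{proof}

For generic $\pi_\eta$, the condition $\eta|_Y=1$ says that $\pi_\eta$ is an $\wt H$-translate of the $\psi$-generic member of its packet. The case $i=0$ of the corollary is therefore the main theorem of \cite{ap18}.

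\begin{remark}
Suppose that $n$ is odd and that $Y$ is a group of $n$ characters of $E^\times/F^\times$. Let $\wt\pi$ be the principal series induced from these characters. Then $A=Y$, there is a single $\mu$, and $U_\mu$ is the sum of the non-trivial characters of $Y$. So $\dim\Ext^i_H[\pi_\eta,\C]$ is the number of $i$-element sets of non-trivial characters of $Y$ with product $\eta$. Only $\pi_1$ is distinguished, while each of the other $n-1$ members has a one-dimensional $\Ext^1$.
\end{remark}

\begin{remark}
For non-generic $\pi$, the fiber over its parameter does not suffice. Take $n=3$ and $\lambda=\nu^{-1}+1+\nu$. Then $\bV=\C^2$, and $\bX$ is the blow-up of the origin with the strict transforms of the two axes removed. The only non-zero perverse cohomology of $\beta_!\Q$ is $\pH^2$. Its part of weight $2$ consists of the sheaves of the plane and the origin, and its part of weight $1$ of the sheaves of the two axes. So the Steinberg and trivial representations have a one-dimensional $\Hom$ and no higher $\Ext$. The two remaining representations have a one-dimensional $\Ext^1$, although the fibers over their parameters are empty.
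\end{remark}

\end{document}
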